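\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newcommand{\nc}{\newcommand}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fn}{\mathfrak n}
\nc{\fu}{\mathfrak u}\nc{\fl}{\mathfrak l}\nc{\ft}{\mathfrak t}\nc{\fs}{\mathfrak s}
\nc{\fgl}{\mathfrak{gl}}
\nc{\C}{\mathbb C}\nc{\Z}{\mathbb Z}\nc{\Q}{\mathbb Q}\nc{\R}{\mathbb R}
\nc{\CO}{\mathcal O}\nc{\cD}{\mathcal D}\nc{\ol}{\overline}
\nc{\sP}{\mathsf P}\nc{\sR}{\mathsf R}\nc{\sB}{\mathsf B}\nc{\sA}{\mathsf A}
\nc{\hw}[1]{\langle #1\rangle}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\sdim}{sdim}\DeclareMathOperator{\atyp}{atyp}
\DeclareMathOperator{\defect}{defect}\DeclareMathOperator{\DS}{DS}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Res}{Res}
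\DeclareMathOperator{\htt}{ht}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ker}{Ker}
\begin{document}

\title[The Kac--Wakimoto conjecture for highest weight modules]
{The Kac--Wakimoto conjecture for highest weight modules over basic and affine Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kac and Wakimoto conjectured, and Serganova proved, that a finite-dimensional irreducible module over a basic Lie superalgebra has non-zero superdimension exactly when it is maximally atypical. We prove a version of this theorem for every irreducible highest weight module $L$ over a basic Lie superalgebra, and for every non-critical one over an affine Lie superalgebra. Namely, the atypicality of $L$ is the largest number of independent, mutually orthogonal isotropic roots which can be specialized to zero without killing the supercharacter of $L$. We also prove that the Duflo--Serganova functors attached to simple roots take $L$ to a semisimple module. Neither integrality nor integrability is assumed. Both results rest on a parity theorem for nilpotent homology, which is proved by means of mixed Hodge modules on configuration spaces.
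\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\fg$ be a basic Lie superalgebra and $L=L(\lambda)$ an irreducible highest weight $\fg$-module. The atypicality of $L$ is the largest number of independent, mutually orthogonal isotropic roots which are orthogonal to $\lambda+\rho$. If $\dim L<\infty$, then
\begin{equation}\label{KW}
\sdim L\ne0\iff \atyp L=\defect\fg .
\end{equation}
This was conjectured in~\cite{KW1} and proved in~\cite{Se}. A refinement for the other values of the atypicality was proposed in~\cite{GKP} and proved in~\cite{Se},\cite{Ku}. In terms of the functors $\DS_x=\Ker x/\operatorname{Im}x$ of~\cite{DS}, it says that $\atyp L$ is the largest rank of an element $x$ with $\DS_xL\neq0$.

The same number governs character formulas. Suppose that $L$ is integrable and that a maximal set $S$ of roots as above consists of simple roots (the KW-condition). Gorelik and Kac~\cite{GK2} proved in many cases, both finite and affine, the formula
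\begin{equation}\label{KWf}
j_\lambda\, Re^{\rho}\ch L=\sum_{w\in W'}\sgn(w)\,
w\Bigl(\frac{e^{\lambda+\rho}}{\prod_{\beta\in S}(1+e^{-\beta})}\Bigr),
\end{equation}
where $R$ is the Weyl denominator, $j_\lambda$ is a positive integer and $W'$ is a subgroup of the Weyl group. In the affine case the $\atyp L$ denominators are what turns theta functions into mock theta functions~\cite{KW2}. However, as noted in~\cite{GK2}, formula~(\ref{KWf}) is not expected to hold in general. Without it, it is not clear that the atypicality can be seen in the character at all, because the poles might cancel.

The main result of this paper is that they never do. Let $\fg$ be basic or affine (twisted or not), let $R_{\bar0}$ be the denominator of $\fg_{\bar0}$, and set $P_L:=R_{\bar0}\sch L$. An {\em iso-set} is a set $\Gamma$ of mutually orthogonal isotropic roots which are linearly independent modulo the imaginary root. We show that the specialization $P_L|_\Gamma$, obtained by setting $e^\gamma=1$ for $\gamma\in\Gamma$, is always defined. We then prove that {\em every} non-critical irreducible highest weight module satisfies
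\begin{equation}\label{main}
\atyp L=\max\{\#\Gamma\ |\ \Gamma\text{ is an iso-set and } P_L|_\Gamma\neq0\},
\end{equation}
see Theorem~\ref{thmKW}. If $\dim\fg<\infty$, there is no condition on $\lambda$.

In Section~\ref{secpar} we prove that each weight space of $H_*(\fn^-,L)$ has an explicit parity. It follows that no cancellation takes place in the Euler characteristic $Re^\rho\ch L$. For $\fgl(m|n)$ and $\mathfrak{osp}(m|2n)$, statements of this kind belong to the Kazhdan--Lusztig theories of \cite{CLW}, \cite{BLW}, \cite{BW}. Our proof is uniform and does not use translation functors, whose absence in the affine case is one of the obstacles named in~\cite{GK2}.

In Section~\ref{secDS} we prove that $\DS_xL$ is semisimple and is determined by $\sch L$ whenever $x$ is supported on an iso-set of simple roots (Theorem~\ref{thmDS}). For finite-dimensional modules this was proved type by type in \cite{HW}, \cite{GH}, \cite{G2}.

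In Sections~\ref{secrefl} and~\ref{secKW} we prove~(\ref{main}). In Section~\ref{secint} we deduce the $\DS$-form of the conjecture for integrable modules. We also obtain the literal analogue of~(\ref{KW}) for non-twisted affine Lie superalgebras with non-zero dual Coxeter number: the graded superdimension of an integrable module is non-zero if and only if the module is maximally atypical. Finally, we show that at every non-critical level $\DS_x$ takes modules over a simple affine vertex superalgebra to modules over the smaller simple affine vertex superalgebra.

The closest earlier results beyond finite dimension are the following. Associated varieties of highest weight $\fgl(m|n)$-modules were studied in~\cite{CS}. Gorelik~\cite{G1} introduced the depth of a module and showed that $\DS$-functors lower the atypicality in category $\CO$, including the affine case. Schmidt~\cite{Sc} recently proved an analogue of~(\ref{KW}) for the relative holomorphic discrete series, and computed $\DS$-functors on unitarizable modules. The images of simple vacuum modules were found for several families of levels in~\cite{GS},\cite{ADS}.

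Several of our tools are borrowed. The link between highest weight modules and configuration spaces is due to \cite{SV}, \cite{KV}, see also~\cite{BFS}. The use of purity follows~\cite{KL}. The factorization by slopes is modelled on~\cite{Re}, and the invariance under twisting on the fibre functor of~\cite{Ka}. The passage from parity to semisimplicity adapts~\cite{CPS}, and the module used in Section~\ref{secrefl} is an analogue of Vogan's $U_\alpha$~\cite{V}.

We do not treat the critical level. For non-integrable $L$ the set $\Gamma$ in~(\ref{main}) need not consist of simple roots. In that case~(\ref{main}) is a statement about characters, and we make no claim about the corresponding functor $\DS_x$.

\section{Preliminaries}
In what follows $\fg=\fn^-\oplus\fh\oplus\fn$ is an indecomposable symmetrizable Kac--Moody superalgebra over $\C$ of finite or affine type. Its simple roots are linearly independent. Thus the finite type $A(n-1,n-1)$ means $\fgl(n|n)$, and its affinizations are the contragredient ones. As in~\cite{GK2}, we fix $\Delta^+_{\bar0}$, with simple roots $\Pi_0$, and consider only the bases $\Pi$ compatible with it. An odd reflection $r_\beta$ adds $\beta$ to $\rho$. We write $Q=\Z\Delta$, $p$ for the parity, and $\delta$ for the minimal imaginary root. If $\dim\fg<\infty$, all conditions involving $\delta$ are void.

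We use shifted weights: $M\hw a$ and $L\hw a$ are the Verma and the irreducible module of highest weight $a-\rho$. The weight $a$ is {\em non-critical} if $(a,\delta)\ne0$, and all highest weights below are non-critical. All congruences are modulo $2$.

\subsection{Root systems}\label{roots}
A root is {\em real} if it is not a multiple of $\delta$. Isotropic roots are understood to be real. A real root $\gamma$ is {\em indivisible} if $\gamma/2\notin\Delta$. The following facts can be read off from the lists of root systems~\cite{vdL}, see also~\cite{GK2},\cite{G1}.

(R1) Real root spaces are one-dimensional, and there are finitely many real roots modulo $\delta$. For indivisible $\gamma$ the roots in $\R_{>0}\gamma$ are $\gamma$ and, if $\gamma$ is odd and non-isotropic, $2\gamma$. For non-isotropic $\gamma$ the numbers $(Q,\gamma^\vee)$ are integers, and they are even if $\gamma$ is odd.

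(R2) If $\beta$ is isotropic and $(\eta,\beta)\ne0$, then the roots in $\eta+\Z\beta$ split into pairs $\{\eta',\eta'+\beta\}$.

(R3) If $\Gamma$ is an iso-set, then the only roots in $\R\Gamma$ are those of $\pm\Gamma$. All maximal iso-sets orthogonal to a non-critical weight $a$ have the same cardinality, denoted by $\atyp a$.

A non-isotropic indivisible root $\gamma$ is {\em integral} for $a$ if $(a,\gamma^\vee)$ is an integer, which is required to be odd when $\gamma$ is odd. This depends only on $a+Q$.

\subsection{Steps}\label{steps}
For $\nu\in Q$ let $c(\nu)$ be the number of pairs $(n,\gamma)$ with $n\geq1$, $\gamma$ a real root and $\nu=n\gamma$. Weights $a,b$ with $a-b\in Q$ are {\em adjacent} if $(a,a)=(b,b)$ and $c(a-b)$ is odd. This means that $b\neq a$ and either $b=r_\gamma a$ with $\gamma$ integral, or $b\in a+\Z\beta$ with $\beta$ isotropic and $(a,\beta)=0$. If moreover $a>b$, we write $a\to b$ and call this a {\em step}. Let $m(a,b)$ be the number of weights $b'$ with $a\to b'\to b$.

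The Shapovalov determinant formula (see~\cite{GK1}) gives the Jantzen sum formula
\begin{equation}\label{Jan}
\sum_{j>0}\ch M^j\hw a=\sum_{a\to b}\pm\ch M\hw b .
\end{equation}
Here the sign is $(-1)^{k-1}$ if $a-b=k\beta$ with $\beta$ isotropic, and it is $+$ otherwise. Hence the composition factors of $M\hw a$ are reached from $a$ by chains of steps. By (R3), steps and odd reflections preserve the atypicality.

\subsection{The function $\ell$}\label{ell}
Put $\kappa=(a,\delta)$, or $\kappa=1$ if $\dim\fg<\infty$. Order $\C$ lexicographically by the real and imaginary parts of $z/\kappa$, and denote this order by $\prec$. Set
$$\ell(a)=\ell_\Pi(a):=\#\{\gamma\in\Delta^+\text{ real}\ |\ (a,\gamma)\prec0\}.$$
This number is finite. From (R1) and (R2) we obtain two rules.

(L1) Let $\alpha\in\Pi$ be non-isotropic. If $\alpha$ is odd or $(a,\alpha)\ne0$, then $\ell(r_\alpha a)\equiv\ell(a)+1+p(\alpha)$.

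(L2) Let $\beta\in\Pi$ be isotropic. If $(a,\beta)\ne0$, then $\ell_{r_\beta\Pi}(a)\equiv\ell_\Pi(a)+1$. If $(a,\beta)=0$, then $\ell_{r_\beta\Pi}(a)=\ell_\Pi(a)\equiv\ell_\Pi(a+t\beta)$ for all $t\in\C$.

The {\em type} of $L=L\hw a$ is $\tau(L):=p(v)+\ell(a)\in\Z/2$, where $v$ is the highest weight vector. By (L2) it does not depend on the base. A direct sum of irreducible modules of the same type is called {\em pure}.

The next lemma is proved in the Appendix.

\begin{lem}\label{twostep}
If $a\to b$, then $m(a,b)+1\equiv p(a-b)+\ell(a)+\ell(b)$.
\end{lem}

\subsection{Numerators and their residues}\label{num}
We grade Chevalley complexes by the total parity, which is the homological degree plus the parity. Let $\CO$ be the category of modules with finite-dimensional weight spaces whose weights lie below finitely many weights. For $M\in\CO$ set
$$P_M:=R_{\bar0}\sch M,\qquad
N_M=N_M^\Pi:=\frac{e^\rho P_M}{\prod_{\gamma\in\Delta^+_{\bar1}}(1-e^{-\gamma})}=\sum_aN_M(a)e^a,$$
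where roots are taken with multiplicities. Then $N_M(a)=\sdim H_*(\fn^-,M)_{a-\rho}$.

We call $M\in\CO$ {\em $r$-bounded} if it is semisimple, its weights lie in one coset of $Q$, and its irreducible summands are, up to parity, composition factors of finitely many Verma modules $M\hw{a_i}$ with $\atyp a_i=r$. This does not depend on the base, since the Verma modules for different bases have the same set of characters. An irreducible module of atypicality $r$ is $r$-bounded.

Let $S\subset\Pi$ be an iso-set. Choose $\chi\in\fh$ equal to $0$ on $S$ and to $1$ on $\Pi\setminus S$. It gives a decomposition $\fg=\fu^-\oplus\fl\oplus\fu$ in which $\fl$ has roots $\pm S$. For $r$-bounded $M$ the eigenspaces of $\chi$ on $M$ and on $C_*(\fu^-,M)$ are finite-dimensional.

\begin{lem}\label{res}
Let $M$ be $r$-bounded.

{\rm(i)} For large $k_\beta$ the number $N_M(a-\sum_{\beta\in S}k_\beta\beta)$ does not depend on the $k_\beta$. Denote it by $\Res_SN_M(a)$. It is zero unless $(a,S)=0$.

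{\rm(ii)} The specialization $P_M|_S$ is defined, and the conditions $P_M|_S\ne0$, $\sch M|_S\neq0$ and $\Res_SN_M\ne0$ are equivalent. They imply $\#S\leq r$.

{\rm(iii)} If $\beta\in\Pi$ is isotropic, then $N_M^{\Pi}+N_M^{r_\beta\Pi}=\Res_\beta N_M^\Pi$.
\end{lem}
\begin{proof}
Put $G=e^\rho\sch C_*(\fu^-,M)$. Then $N_M=G/\prod_{\beta\in S}(1-e^{-\beta})$, so $\Res_SN_M(a)$ is the sum of the coefficients of $G$ over $a+\Z S$. This sum is zero unless $(a,S)=0$, because typical $\fgl(1|1)$-modules have zero superdimension. The series $G|_S$, $P_M|_S$ and $\sch M|_S$ differ by invertible factors. The support of $N_M$ consists of weights of atypicality $r$. This proves (i) and (ii).

For $S=\{\beta\}$ we have $N_M^{\Pi}=G\sum_{k\leq0}e^{k\beta}$ and $N_M^{r_\beta\Pi}=G\sum_{k>0}e^{k\beta}$, which gives (iii).
\end{proof}

\section{Parity of the homology of irreducible modules}\label{secpar}
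\subsection{Main result}
\begin{thm}\label{parity}
Let $L$ be a non-critical irreducible highest weight module. For each $b$ the superspaces $H_*(\fn^-,L)_{b-\rho}$ and $H^*(\fn,L)_{b-\rho}$ are homogeneous of total parity $\tau(L)+\ell(b)$.
\end{thm}

The two spaces are dual to each other via the Chevalley automorphism, so we consider the first one. Set $h_i(a,b):=\dim H_i(\fn^-,L\hw a)_{b-\rho}$. By Lemma~\ref{twostep}, it suffices to prove the following statement.

$(*)$ {\em If $h_i(a,b)\ne0$, then there is a chain $a=b_0\to\dots\to b_k=b$ with $i\equiv\sum_j(m(b_{j-1},b_j)+1)$.}

We fix a finite interval in the ordered set of weights and work inside it. The numbers $h_i(a,b)$ are stalk dimensions of pure sheaves, so they satisfy a recursion of Kazhdan--Lusztig type. We factor the matrix of this recursion into contributions of single steps, and then find the parity of each contribution.

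\subsection{Configuration spaces}
Let $\nu=\gamma_1+\dots+\gamma_n$ with $\gamma_i\in\Pi$, and let $\Sigma\subset S_n$ be the stabilizer of $(\gamma_1,\dots,\gamma_n)$. For a small $\epsilon\ne0$ consider the multivalued function
\begin{equation}\label{master}
\prod_{i\ne j}(t_i-t_j)^{\epsilon(\gamma_i,\gamma_j)/2}\prod_it_i^{-\epsilon(a-\rho,\gamma_i)} .
\end{equation}
It is homogeneous of degree $\frac{\epsilon}{2}(\|a-\nu\|^2-\|a\|^2)$. It defines a $\Sigma$-equivariant local system of rank one on $\{t_i\ne0,\ t_i\ne t_j\}\subset\C^n$. We twist the equivariant structure by the sign of the permutation induced on $\{i\ |\ \gamma_i\text{ is even}\}$.

Let $I=I_{a,\nu}$ be the perverse intersection complex of this local system on $\C^n$, and let $K=K_{a,\nu}$ be its restriction to $T=(\C^*)^n$. {\em All cohomology groups below are replaced by their $\Sigma$-invariants.} Since $I$ is conic, its stalk $I_0$ at the origin is $R\Gamma(\C^n,I)$.

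\begin{prop}\label{dict}
For small $\epsilon$ one has $\dim H^{-i}(I_0)=h_i(a,a-\nu)$.
\end{prop}
\begin{proof}
We use two known results. The first is \cite[\S\S5,6]{KV}: for a central arrangement in $\C^n$ with exponents close to zero, $H^{k-n}(\C^n,I)$ is the $k$th cohomology of the complex of flag forms, compatibly with finite symmetry groups.

The second is \cite[\S\S5,6]{SV}. Let $\tilde\fg$ be the contragredient Lie algebra with $n$ simple roots whose scalar products are $(\gamma_i,\gamma_j)$. Let $\tilde L$ be its irreducible module whose highest weight has scalar products $(a-\rho,\gamma_i)$ with these roots. Then the flag forms of degree $n-i$ for~(\ref{master}) are the multilinear part of $C_i(\tilde\fn^-,\tilde L)$, tensored with the sign character.

Now $\fn^-$ and $L\hw a$ are the images of the Shapovalov maps on a free Lie superalgebra and on a tensor algebra. These maps are obtained from the multilinear ones by symmetrizing in equal even generators and antisymmetrizing in equal odd ones. So the weight space of $C_*(\fn^-,L\hw a)$ in question is the corresponding $\Sigma$-isotypic part of the multilinear complex. This matches our twist.
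\end{proof}

The proposition holds for every symmetric matrix $((\alpha,\alpha'))_{\alpha,\alpha'\in\Pi}$.

Consider the stratum where $t_i=0$ exactly for $i\in J$, and let $\nu'=\sum_{i\in J}\gamma_i$. The factors $t_j-t_i$ with $i\in J$, $j\notin J$ are invertible near this stratum and equal to $t_j$ on it. Hence
\begin{equation}\label{fact}
I_{a,\nu}\big|_{\text{stratum}}\cong (I_{a,\nu'})_0\otimes K_{a-\nu',\nu-\nu'} .
\end{equation}

\subsection{Reduction to rational parameters}
Let $\mathbf d$ be the vector of the numbers $(\alpha,\alpha')$ and $(a,\alpha)$, where $\alpha,\alpha'\in\Pi$ and $a$ is the top of our interval. Let $V$ be the smallest subspace defined over $\Q$ which contains $\mathbf d$. The numbers $h_i$ make sense for every $\mathbf d'\in V$, and they are constant on a dense Zariski open set $V^\circ$.

By Proposition~\ref{dict}, for small $\epsilon$ they are determined by the point $\exp(\pi\sqrt{-1}\,\epsilon\mathbf d')$ of the torus $\exp V$. They do not change when an automorphism of the coefficient field $\C$ is applied to this point. The one-parameter subgroup $\exp(\C\mathbf d)$ is Zariski dense in $\exp V$. So for very general $\epsilon$ the point attached to $\mathbf d$ is generic over $\Q$, as is the point attached to a very general $\mathbf d'\in V^\circ$. Two generic points are conjugate. Therefore the numbers $h_i$ at $\mathbf d$ are the same as on $V^\circ$.

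Choose a rational point of $V^\circ$ outside finitely many hyperplanes. It gives a superalgebra with the same roots (only the parameter of $D(2,1,\cdot)$ can change), non-critical weights, and the same steps in our interval. So in proving $(*)$ we may assume that $\mathbf d$ and $\epsilon$ are rational.

\subsection{The recursion}
Our local systems now have finite order. Thus $I$ underlies a pure Hodge module of weight $n$ with coefficients in a cyclotomic field $E$, and~(\ref{fact}) holds for mixed Hodge modules~\cite{Sa}. For a complex $C$ of mixed Hodge structures put
$$[C]=\sum_{i,w}(-1)^i\dim_E\operatorname{gr}^W_wH^i(C)\,v^w.$$
A bar denotes the substitution $v\mapsto v^{-1}$. Define unitriangular matrices, indexed by our interval, by
$$\sP(a,a-\nu)=v^{-n}[I_0],\qquad \sR(a,a-\nu)=v^{-n}[R\Gamma(T,K)] .$$

The weights of $I_0$ are at most $n$, and those of $R\Gamma(\C^n,I)$ are at least $n$. So $I_0$ is pure, and
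\begin{equation}\label{Pform}
\sP(a,b)=\sum_i h_i(a,b)(-v)^{-i}.
\end{equation}
This lies in $v^{-1}\Z[v^{-1}]$ if $b\ne a$.

Up to a Tate twist, the Verdier dual of $I$ is obtained from $I$ by complex conjugation on $E$. Hence replacing $R\Gamma$ by $R\Gamma_c$ turns $\sP$ and $\sR$ into $\ol\sP$ and $\ol\sR$. Computing $[R\Gamma_c(\C^n,I)]$ stratum by stratum with~(\ref{fact}), we get
\begin{equation}\label{rec}
\ol\sP=\sP\,\ol\sR,\qquad\text{and therefore}\qquad \sR\,\ol\sR=1 .
\end{equation}

\subsection{Factorization of $\sR$}\label{factor}
Let $\nu\ne0$. If $\|a-\nu\|^2\ne\|a\|^2$, then $K$ has non-trivial monodromy along the diagonal $\C^*$, and $R\Gamma(T,K)=0$. Otherwise $K$ is the pull-back of a complex $K'$ on $T'=T/\C^*$, and
$$R\Gamma(T,K)\cong R\Gamma(T',K')\otimes H^*(\C^*).$$
In the second case put $\sB(a,a-\nu)=v^{-n}(1-v^2)[R\Gamma_c(T',K')]$. All other entries of $\sB$ are zero.

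Let $j:T'\to Z$ be the smooth projective toric compactification given by the Weyl chambers of $S_n$. Its boundary divisors $D_J$ are indexed by the proper non-empty subsets $J\subset\{1,\dots,n\}$. Along $D_J$ the $t_i$ with $i\in J$ are infinitely small compared with the others. The strata of $Z$ correspond to flags $J_1\subset\dots\subset J_k=\{1,\dots,n\}$. Their $\Sigma$-orbits correspond to chains $0=\nu_0<\nu_1<\dots<\nu_k=\nu$, where $\nu_l=\sum_{i\in J_l}\gamma_i$.

Near such a stratum, the factors $1-t_i/t_j$ with $i,j$ in different blocks are invertible, and they equal $1$ on the stratum. So $K'$ is locally the external product of a complex on the stratum and of rank one local systems in the $k-1$ normal directions. The exponents of the latter are $\frac\epsilon2(\|a-\nu_l\|^2-\|a\|^2)$.

If one of these exponents is non-zero, then $Rj_*K'$ vanishes on the stratum. Otherwise the complex on the stratum is the product of the complexes $K'_{a-\nu_{l-1},\nu_l-\nu_{l-1}}$, and each normal direction contributes a factor $1-v^2$. In both cases the orbit of the stratum contributes
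\begin{equation}\label{chain}
\sB(a,a-\nu_1)\,\sB(a-\nu_1,a-\nu_2)\cdots\sB(a-\nu_{k-1},a-\nu)
\end{equation}
to $v^{-n}(1-v^2)[R\Gamma(Z,Rj_*K')]$. Therefore $\sR=\sum_{k\geq0}\sB^k$.

Choose a rational linear function $\xi$ on $Q$, and define the slope of $\nu$ to be $\xi(\nu)/\htt\nu$. We take $\xi$ generic, so that among the differences of weights in our interval, equal slopes occur only for proportional vectors. For a slope $\mu$ put $\eta=\xi-\mu\htt$. Let $\sR_\mu$ be the unitriangular matrix whose entry $(a,a-\nu)$, for $\nu\ne0$, is defined as follows. It is zero if $\eta(\nu)\ne0$. Otherwise it is the sum of~(\ref{chain}) over the chains with all $\eta(\nu_l)\geq0$.

Cut each chain at the corners of the lower convex hull of the points $(\htt\nu_l,\xi(\nu_l))$. This gives
\begin{equation}\label{HN}
\sR=\prod_\mu\sR_\mu\qquad\text{(in order of increasing $\mu$).}
\end{equation}

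Now let $\nu\neq0$, $\eta(\nu)=0$ and $\|a-\nu\|^2=\|a\|^2$. Let $D_-$ be the union of the divisors $D_J$ with $\eta(\sum_{i\in J}\gamma_i)<0$. By the above,
$$\sR_\mu(a,a-\nu)=v^{-n}(1-v^2)[\mathcal W],\qquad\text{where }\ \mathcal W:=R\Gamma(Z,D_-;Rj_*K').$$

\subsection{The factors}
\begin{prop}\label{wall}
The total dimension of $H^*(\mathcal W)$ is $1$ if $a\to a-\nu$, and it is $0$ otherwise.
\end{prop}
\begin{proof}
{\em Step 1.} Rescale $\eta$ so that it is integral, and let $\eta^\sharp\in\fh^*$ satisfy $(\eta^\sharp,\cdot)=\eta$ on $Q$. We show that the dimension does not change when $a$ is replaced by $a+t\eta^\sharp$, $t\in\C$.

This replacement multiplies~(\ref{master}) by a power of the function $g=\prod t_i^{\eta(\gamma_i)}$ on $T'$. The divisor of poles of $g$ in $Z$ is supported exactly on $D_-$. Let $j_C$ be the inclusion of $\{|g|>C\}\subset T'$ into $Z$. Near a point outside $D_-$ the function $g$ is bounded, so $\varinjlim_CRj_{C*}K'$ has zero stalk there.

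Near a point of $D_-$ we use the product structure of~\S\ref{factor}. We can choose the normal coordinates so that $g$ is a monomial in them with at least one negative exponent. The part of a punctured polydisc where $|g|>C$ is defined by a non-empty convex condition on the logarithms of the absolute values. So its inclusion into the punctured polydisc is a homotopy equivalence, and $Rj_*K'\to Rj_{C*}K'$ is an isomorphism on the stalk. Since $Z$ is compact, we obtain
$$H^*(\mathcal W)=\varinjlim_CH^*\bigl(\C^*,\{|z|>C\};Rg_*K'\bigr).$$

Take a ray from $0$ to $\infty$ along which $Rg_*K'$ is locally constant. Its cohomology relative to $\{|z|>C\}$ is zero. So the right-hand side depends only on the restriction of $Rg_*K'$ to the complement of the ray. Twisting by a power of $z$ does not change this restriction.

{\em Step 2.} Replace $a$ by $a+t\eta^\sharp$ with $t$ small and generic. This does not affect whether $a\to a-\nu$. Now the conditions $0<\nu'\leq\nu$ and $\|a-\nu'\|^2=\|a\|^2$ force $\nu'\in\Q\nu$. The monodromy around each component of $D_-$ is non-trivial, so $\mathcal W=R\Gamma(T',K')$. By duality it remains to show that $H_c^*(T,K)$ has dimension $2$ if $a\to a-\nu$, and is zero otherwise.

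Disregard all weights which are not $\geq a-\nu$. Put $a_0=a$, and let $a_1>\dots>a_k$ be the weights with $a\to a_l$. If $\nu$ is a multiple of an isotropic root $\beta$, then $a_l=a-l\beta$; otherwise $k\leq1$. By~(\ref{Jan}) and descending induction on $l$, the maximal submodule of $M\hw{a_l}$ is $L\hw{a_{l+1}}$, and it is zero for $l=k$. Hence $h_i(a_l,b)$ is $1$ for $b=a_{l+i}$ and $0$ otherwise.

Pass to $\C^n/\Sigma$, replacing each complex by the invariants of its direct image. Let $K_!$ be the extension of $K$ by zero, and let $I''$ be the kernel of the surjection of perverse sheaves $K_!\to I$. Adding $a-a_1$ at the origin makes $I':=I_{a_1,\nu-(a-a_1)}$ a perverse sheaf on $\C^n/\Sigma$. If $k=0$ we put $I'=0$.

By~(\ref{fact}) and Proposition~\ref{dict}, $I''$ and $I'$ have isomorphic restrictions to all strata. Namely, on the stratum with $a-a_l$ at the origin, $l\geq1$, both are $K_{a_l,\nu-(a-a_l)}[l-1]$. On the other strata both vanish. So $I''$ has no quotient supported on the strata with $l\geq2$, and therefore it surjects onto the intermediate extension $I'$. The kernel is a perverse sheaf all of whose stalks have zero Euler characteristic, so it is zero. We get an exact sequence
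$$0\to I'\to K_!\to I\to0 .$$

The groups $H_c^*(I')$ and $H_c^*(I)$ are dual to stalks at the origin (for $-\epsilon$). If $a-\nu=a_k$, they are one-dimensional and lie in degrees $k-1$ and $k$ respectively, so the connecting map is zero. Otherwise both vanish. The assertion follows.
\end{proof}

\subsection{End of the proof of Theorem~\ref{parity}}
Put $z=v-v^{-1}$. By Proposition~\ref{wall}, $\sR_\mu=1+z\sA_\mu$, where $\sA_\mu(a,b)=\pm v^{w(a,b)}$ for the steps $a\to b$ of slope $\mu$, and the other entries are zero.

Write $\sR=1+z\sA$. The relation $\sR\ol\sR=1$ reads $\sA-\ol\sA=z\sA\ol\sA$. Dividing by $z$ and setting $v=1$, we get $\frac{d\sA}{dv}(1)=\sA(1)^2$. By~(\ref{HN}), $\sA-\sum_\mu\sA_\mu$ is divisible by $z$, and $\frac{dz}{dv}(1)=2$. Hence
$$\sum_\mu\frac{d\sA_\mu}{dv}(1)\equiv\Bigl(\sum_\mu\sA_\mu(1)\Bigr)^2,$$
that is, $w(a,b)\equiv m(a,b)$ for each step.

Call a matrix {\em graded} if each exponent of $v$ in its entry $(a,b)$ is congruent to $\sum(m+1)$, summed over some chain of steps from $a$ to $b$. We have shown that each $\sR_\mu$ is graded. Therefore $\sR$ and $\ol\sR$ are graded. By~(\ref{rec}),
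$$\ol\sP(a,b)-\sP(a,b)=\sum_{a\geq b'>b}\sP(a,b')\ol\sR(b',b).$$
For $b\neq a$ the two terms on the left have no monomials in common. So $\sP$ is graded, by induction on $a-b$. In view of~(\ref{Pform}), this is $(*)$.\qed

\section{The functor $\DS_x$ on irreducible modules}\label{secDS}
\subsection{Main result}\label{DSsetup}
Let $S\subset\Pi$ be an iso-set, possibly empty. Let $x=\sum_{\beta\in S}x_\beta$, where $x_\beta$ is a non-zero vector of $\fg_\beta$ or of $\fg_{-\beta}$. Using odd reflections, we assume that $x_\beta\in\fg_{-\beta}$.

We keep the notation of~\S\ref{num} and write $\fl=\ft\oplus\fs$, where $\fs\cong\fgl(1|1)^{\#S}$ and $\ft\subset\fh$ is central in $\fl$. We can arrange that $\chi\in\ft$, if necessary by adding to $\fg$ a central line which acts by zero. Then
$$\fg_x:=\DS_x\fg=\fn_x^-\oplus\ft\oplus\fn_x,\qquad \fn^-_x=\DS_x\fu^-,\quad\fn_x=\DS_x\fu.$$
Each weight of $\ft$ is the restriction $\ol\mu$ of a weight $\mu$ orthogonal to $S$, which is unique modulo $\C S$. By (L2), $\ell(\mu+\rho)\bmod 2$ depends only on $\ol\mu$.

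\begin{thm}\label{thmDS}
Let $L$ be a non-critical irreducible highest weight module. Then $\DS_xL$ is a direct sum of irreducible highest weight $\fg_x$-modules. In a summand of highest weight $\ol\mu$, the highest weight vector has parity $\tau(L)+\ell(\mu+\rho)$.

In particular, $\DS_xL$ is determined by its supercharacter $\sch L|_S$, and it is non-zero if and only if $P_L|_S\ne0$.
\end{thm}

We need one more fact from the lists of root systems. Let $\Delta'$ be the set of real roots which are orthogonal to $S$ and do not lie in $\pm S+\Z\delta$.

(R4) There is $Y\in\fh$ equal to $1$ on $S$ and to $0$ on $\Delta'\cup\{\delta\}$. If $\Delta'\ne\emptyset$, then $Y$ acts on $\fg_x$ by zero.

Indeed, in the classical series $\Delta'$ consists of the roots which do not involve the coordinates $\varepsilon_i,\delta_j$ occurring in $S$. If $\Delta'\neq\emptyset$, then $\fg_x$ is the algebra of the same series built on the remaining coordinates. In the exceptional cases $\#S\leq1$ and the finite part of $\Delta'$ is $A_2$, $A_1$ or empty for $\#S=1$. See~\cite{DS},\cite{G1}.

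\subsection{Even complexes}
By a {\em complex} we mean a $\fg$-module $X$ on which $\ft$ acts diagonally, with an odd operator $\partial$ such that $\partial^2=0$ and $[\partial,g]=[x,g]$ for $g\in\fg$. In other words, it is a $\Z/2$-graded differential module over $(\fg,\operatorname{ad}x)$. Its cohomology $H(X)$ is a $\fg_x$-module. A weight module $M$ is a complex with $\partial=x$, and $H(M)=\DS_xM$. Let $\cD$ be the derived category of complexes.

Denote by $G(X)$ and $F(X)$ the total cohomology of $C_*(\fu^-,X)$ and of $C^*(\fu,X)$ respectively. These are additive functors on $\cD$ with values in $\ft$-graded superspaces. We call $X$ {\em even} if $G(X)$ and $F(X)$ have only non-critical weights, and $G(X)_{\ol\mu}$, $F(X)_{\ol\mu}$ have parity $\ell(\mu+\rho)$ for all $\ol\mu$.

\begin{lem}\label{Leven}
An irreducible module $L$ of type $0$ is an even complex.
\end{lem}
\begin{proof}
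Let $C=C_*(\fu^-,L)$, with Chevalley differential $d$. The part of $C$ whose weights are not orthogonal to some $\beta\in S$ is acyclic for $d+x$, a homotopy being given by $\fg_\beta$.

Further, $C_*(\fn^-,L)=\C[u_\beta]_{\beta\in S}\otimes C$, with even variables $u_\beta$ and differential $d+\sum x_\beta\,\partial/\partial u_\beta$. For large $k_\beta$, its component of weight $\mu-\sum k_\beta\beta$ is isomorphic to $\bigoplus_{\mu'\in\mu+\Z S}C_{\mu'}$ with differential $d+x$. So $G(L)_{\ol\mu}$ is a weight space of $H_*(\fn^-,L)$, and Theorem~\ref{parity} applies.

The space $F(L)$ is dual to the space $G(L)$ for the image $x'$ of $x$ under the Chevalley automorphism. To $x'$ we apply the same argument, with the base obtained by odd reflections in $S$, and we use (L2).
\end{proof}

\begin{lem}\label{generic}
Let $(\mu,S)=0$, with $\mu+\rho$ non-critical, and let $\lambda=\mu+\sum t_\beta\beta$ with generic $t_\beta\in\C$. Then $\DS_xL(\lambda)$ is irreducible of highest weight $\ol\mu$.
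\end{lem}
\begin{proof}
Put $L=L(\lambda)$ and $N=\DS_xL$. We grade by the eigenvalue of $Y-\lambda(Y)$, called the $Y$-degree. By genericity, chains of steps starting from $\lambda+\rho$ use only the roots of $S\cup\Delta'$. So, by $(*)$, $H_*(\fn^-,L)$ has $Y$-degrees $\leq0$.

In each eigenspace of $\chi$ on $H_*(\fu^-,L)$, the part of the largest $Y$-degree survives in $H_*(\fn^-,L)$. Hence $H_*(\fu^-,L)$ has $Y$-degrees $\leq0$. The base obtained by odd reflections in $S$ gives the opposite inequality. So $H_*(\fu^-,L)$ lies in $Y$-degree $0$.

We claim that $N$ is generated by its highest weight vector. If $\Delta'=\emptyset$, then $H_*(\fu^-,L)$ is one-dimensional. Thus $L\cong U(\fu^-)$ and $N\cong U(\fn_x^-)$, as required.

Let $\Delta'\ne\emptyset$. By (R4), each $Y$-component $N^{(y)}$ is a $\fg_x$-module. Grade $C_*(\fu^-,L)$ by the sum of the homological degree and the $Y$-degree. Both $d$ and $x$ have degree $-1$. By the above, $G(L)$ lies in degrees $\geq0$, and its degree $0$ part is the highest weight line.

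There is a spectral sequence $H_i(\fn_x^-,N^{(y)})\Rightarrow G(L)_{i+y}$. In it, a class in $H_0(\fn_x^-,N^{(y)})$ can be hit only from $H_i(\fn_x^-,N^{(y+1-i)})$ with $i\geq2$. If $\bigoplus_{y<0}N^{(y)}$ were non-zero, its top $\chi$-eigenspace would survive and give classes of negative degree. So $N^{(y)}=0$ for $y<0$. Then all of $H_0(\fn^-_x,N^{(0)})$ survives, and it is the highest weight line. The same argument for $x'$, with $-Y$ in place of $Y$, applies to the dual of $N$ and gives $N^{(y)}=0$ for $y>0$. This proves the claim.

The claim also holds for $x'$, that is, for the dual of $N$. Hence $N$ is irreducible.
\end{proof}

\begin{prop}\label{split}
Let $X$ be an even complex. Suppose that the eigenspaces of $\chi$ on $H(X)$ are finite-dimensional, with eigenvalues in $c-\Z_{\geq0}$. Then $H(X)$ is a direct sum of irreducible highest weight modules, and a highest weight vector of weight $\ol\mu$ has parity $\ell(\mu+\rho)$.
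\end{prop}
\begin{proof}
Let $c$ be the top eigenvalue, and take a homogeneous vector $u\ne0$ in $H(X)$ of a weight $\ol\mu$ with $\ol\mu(\chi)=c$. In this degree $F(X)=H(X)=G(X)$, so $u$ has parity $\ell(\mu+\rho)$. Let $L'$ be the module of Lemma~\ref{generic}, taken of type $0$. We construct morphisms $L'\to X\to L'$ in $\cD$.

Let $(X_1,X_2)$ be $(L',X)$ or $(X,L')$. The standard relative resolution of $X_1$ shows that $\Hom_\cD(X_1,X_2)$ is the even cohomology of the Chevalley complex
\begin{gather*}
\Hom_\ft(\Lambda(\fg/\ft)\otimes X_1,X_2)=\prod_j\mathcal K_j,\\
\mathcal K_j=\Hom_\ft\bigl(\Lambda\fs\otimes C_*(\fu^-,X_1)_j,\ C^*(\fu,X_2)_j\bigr).
\end{gather*}
Here $j$ is the eigenvalue of $\chi$. Since one of $X_1,X_2$ is $L'$, only $j\in c-\Z_{\geq0}$ occur.

The differential maps $\mathcal K_j$ into $\prod_{j'\leq j}\mathcal K_{j'}$, and its diagonal part is the Chevalley differential of $\fs$. The complex $(\fs,\operatorname{ad}x)$ is acyclic, so
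$$H(\mathcal K_j)=\Hom_\ft(G(X_1)_j,F(X_2)_j).$$
This space is even, by Lemma~\ref{Leven} and the assumption on $X$. The obstructions to extending an even cocycle of $\mathcal K_c$ to $\mathcal K_{c-1},\mathcal K_{c-2},\dots$ are odd classes, so they vanish. Thus every even $\ft$-map $H(X_1)_c\to H(X_2)_c$ comes from a morphism in $\cD$.

We obtain morphisms $L'\to X\to L'$ which take the highest weight vector of $H(L')$ to $u$ and back. Since $H(L')$ is irreducible, their composition is an isomorphism. So $X\cong L'\oplus X'$ in $\cD$, and $X'$ again satisfies the hypotheses. Repeating this, we exhaust each eigenspace of $\chi$ on $H(X)$ in finitely many steps.
\end{proof}

Theorem~\ref{thmDS} follows from Lemma~\ref{Leven}, Proposition~\ref{split} and Lemma~\ref{res}~(ii). For $S=\emptyset$ the proposition says that a module in $\CO$ is pure if its weights lie in one coset of $Q$ and its homology and cohomology have the parity described in Theorem~\ref{parity}.

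\section{Reflections of numerators}\label{secrefl}
By Theorem~\ref{parity}, if $M$ is pure of type $\tau$, then for every base
\begin{equation}\label{sign}
(-1)^{\tau+\ell(a)}N_M(a)=\dim H_*(\fn^-,M)_{a-\rho}\geq0 .
\end{equation}
In this section we draw one consequence for isotropic simple roots and one for non-isotropic ones.

\subsection{Isotropic roots}
\begin{lem}\label{tail}
Let $M$ be pure and $r$-bounded, and let $S\subset\Pi$ be an iso-set. If $(a,S)=0$ and $N_M(a)\ne0$, then $\Res_SN_M(a)\ne0$.
\end{lem}
\begin{proof}
Let $\beta\in S$. By~(\ref{sign}) and (L2), the numbers $N^\Pi_M(a)$ and $N_M^{r_\beta\Pi}(a)$ do not have opposite signs. By Lemma~\ref{res}~(iii), $N_M(a-k\beta)\ne0$ for all large $k$. Apply this to the roots of $S$ in turn.
\end{proof}

\subsection{Non-isotropic roots}
\begin{prop}\label{refl}
Let $M$ be pure and $r$-bounded, let $\alpha\in\Pi$ be non-isotropic, and put $s=r_\alpha$. There is a pure $r$-bounded module $M'$ with
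$$N_{M'}=\begin{cases}N_M-(-1)^{p(\alpha)}sN_M&\text{if $\alpha$ is integral for $M$},\\ sN_M&\text{otherwise.}\end{cases}$$
If $N_M(a)\ne0$ and $(a,\alpha)\ne0$, then $N_{M'}(sa)\neq0$.
\end{prop}
\begin{proof}
The last assertion follows from the formula, (\ref{sign}) and (L1).

Let $L$ be a summand of $M$. It is a composition factor of some $M\hw{a_i}$. We construct a module $L'$ with the required numerator, such that its composition factors occur in $M\hw{a_i}$ or in $M\hw{sa_i}$. It will be pure, of a type depending only on $\tau(L)$. The direct sum $M'$ of the modules $L'$ then has finite multiplicities by~(\ref{sign}), so it is $r$-bounded.

Suppose that $\alpha$ is not integral. The Enright functor is then an equivalence which takes $M\hw b$ to $M\hw{sb}$ and $L\hw b$ to $L\hw{sb}$, see~\cite{IK} and \cite[\S8.1]{GK2}. We take for $L'$ the image of $L$, with the parity for which $N_{L'}=sN_L$. By (L1), its type is $\tau(L)+1+p(\alpha)$.

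Suppose that $\alpha$ is integral, and let $e,f$ be its Chevalley generators. In the rest of the proof, $\fg=\fu^-\oplus\fl\oplus\fu$ is the decomposition in which $\fl$ is generated by $\fh,e,f$. If $f$ acts locally nilpotently on $L$, we take $L'=L\oplus L$. Otherwise $f$ is injective on $L$ and, by self-duality, $e$ is surjective.

For a module $X$ on which $f$ is injective, let $\Phi X$ be the submodule of $X[f^{-1}]/X$ on which $e$ acts locally nilpotently. We take for $L'$ the module $\Phi L$ with its parity reversed.

The module $\Phi L$ is an $\alpha$-integrable subquotient of $M\hw{a_i}[f^{-1}]$. The twist of $M\hw{a_i}[f^{-1}]/M\hw{a_i}$ by $s$ has the character of $M\hw{sa_i}$, and an $\alpha$-integrable module is isomorphic to its twist. So $\Phi L$ lies in $\CO$ and has the required composition factors.

The functor $\Phi$ commutes with tensoring by finite-dimensional $\fl$-modules. Hence it commutes with forming the complexes $C_*(\fu^-,L)$ and $C^*(\fu,L)$. Each term $X$ of these complexes is a direct sum of $\fl$-modules of finite length on which $f$ is injective and $e$ is surjective. By the representation theory of $\mathfrak{sl}_2$ and $\mathfrak{osp}(1|2)$, $X$ is a sum of irreducible Verma modules and of projective covers of the non-singular ones.

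Let $b-sb=n\alpha$ with $n>0$, and label weight spaces by shifted weights. The functor $\Phi$ takes the irreducible Verma module of highest weight $sb$ to the finite-dimensional module of highest weight $b$. It kills the projective modules, including the singular Verma modules. Checking on these indecomposables, we get natural exact sequences
\begin{gather*}
0\to(X^e)_b\xrightarrow{\,f^n\,}(X^e)_{sb}\xrightarrow{f^{-n}}(\Phi X)^e_b\to0,\\
0\to(\Phi X)^e_b\xrightarrow{\,f^n\,}(X/fX)_{sb}\xrightarrow{\,e^n\,}(X/fX)_b\to0 .
\end{gather*}

Apply the first sequence to $C^*(\fu,L)$ and the second to $C_*(\fu^-,L)$. The terms without $\Phi$ compute $H^*(\fn,L)$ and $H_*(\fn^-,L)$ at $b$ and $sb$. By (L1), $\ell(b)+\ell(sb)\equiv1+p(n\alpha)$. So, by Theorem~\ref{parity}, the maps between these groups in the long exact sequences vanish.

Consequently $H^*(\fu,\Phi L)$ and $H_*(\fu^-,\Phi L)$ are sums of finite-dimensional $\fl$-modules. In both, the highest weight vectors of weight $b$ have parity $\tau(L)+1+\ell(b)$ and span a space of dimension $|N_L(b)|+|N_L(sb)|$. Each of these $\fl$-modules contributes to the (co)homology of $\fn$ or $\fn^-$ one class at $b$ and one at $sb$, and their parities differ by $1+p(n\alpha)$. Thus $L'$ has the required numerator. By Proposition~\ref{split} for $S=\emptyset$, it is pure of type $\tau(L)$.
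\end{proof}

\subsubsection{}\label{Prefl}
The reflection $s$ permutes the positive odd roots other than $\alpha$. So the proposition shows that $sP_M$ is a linear combination of $P_M$ and $P_{M'}$, and that $P_{M'}$ is a linear combination of $P_M$ and $sP_M$. In both cases the coefficients are $0$ or monomials $\pm e^\nu$.

\section{Proof of the Kac--Wakimoto conjecture}\label{secKW}
\subsection{Main result}
\begin{thm}\label{thmKW}
Let $\fg$ be a basic or affine Lie superalgebra and let $L$ be a non-critical irreducible highest weight $\fg$-module. For every iso-set $\Gamma$, the support of $P_L=R_{\bar0}\sch L$ meets each coset of $\Z\Gamma$ in a finite set, and
$$\atyp L=\max\{\#\Gamma\ |\ P_L|_\Gamma\ne0\}.$$
\end{thm}

\subsection{Making an iso-set simple}\label{proc}
Let $\Gamma$ be an iso-set. By (R3), there is a real linear function $\phi$ on $Q$ with $\phi(\delta)>0$ which kills no roots except those of $\pm\Gamma$. The set $\Xi=\{\gamma\in\Delta^+\,|\,\phi(\gamma)<0\}$ is finite. If it is non-empty, it contains a simple root $\alpha$, and we make one of two moves.

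If $\alpha$ is isotropic, we replace $\Pi$ by $r_\alpha\Pi$. If $\alpha$ is non-isotropic, we replace $\Gamma,\phi$ by $r_\alpha\Gamma,r_\alpha\phi$.

The new set $\Xi$ is $\Xi\setminus\R\alpha$ in the first case and $r_\alpha(\Xi\setminus\R\alpha)$ in the second. After finitely many moves $\Xi$ is empty. Then $\Gamma$ consists of simple roots, up to signs.

\subsection{The upper bound}
We show by induction on $\#\Xi$ that for every $r$-bounded module $M$ the specialization $P_M|_\Gamma$ is defined, and that it vanishes if $\#\Gamma>r$. We may assume that $M$ is pure. For $\Xi=\emptyset$ this is Lemma~\ref{res}~(ii). A move of the first kind does not change $P_M$. For a move of the second kind, the assertion for $P_M$ and $\Gamma$ is equivalent to the assertion for $r_\alpha P_M$ and $r_\alpha\Gamma$. The latter follows from~\S\ref{Prefl} and the induction hypothesis.

\subsection{The lower bound}
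Let $r=\atyp L$. Call a module $M$ {\em derived} if it is pure and $r$-bounded, and $P_M$ is a finite sum of terms $\pm e^\nu wP_L$ with $w\in W$. The module $L$ is derived. By~\S\ref{Prefl}, if $M$ is derived, then so is the module $M'$ of Proposition~\ref{refl}. We prove the following claim by induction on $j\leq r$.

{\em There are a derived module $M$, a base $\Pi$, an iso-set $S\subset\Pi$ with $\#S=j$, and a weight $a$ orthogonal to $S$, such that $N_M^\Pi(a)\ne0$.}

For $j=0$ take $M=L$ and let $a$ be its shifted highest weight. Assume the claim for some $j<r$. Let $\Theta$ be the set of roots $\gamma\notin S$ such that $S\cup\{\gamma\}$ is an iso-set orthogonal to $a$. Since $\atyp a=r$, it is non-empty by (R3). It is finite because $a$ is non-critical.

Start from a function $\phi$ which is zero on $S$ and positive on $\Pi\setminus S$. Move it along a generic path inside $\{\phi(S)=0,\ \phi(\delta)>0\}$ until it first vanishes on some $\gamma\in\Theta$. At this point $\phi$ kills only the roots of $\pm\Gamma$, where $\Gamma=S\cup\{\g%
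amma\}$, and the set $\Xi$ does not meet $\Theta$.

By Lemma~\ref{tail}, we may replace $a$ by $a-\sum_{\beta\in S}k_\beta\beta$ with any sufficiently large $k_\beta$. This does not change $\Theta$, and $a$ stays orthogonal to $\Gamma$. Choose the $k_\beta$ so that $(a,\eta)\ne0$ for all $\eta\in\Xi$ with $(\eta,S)\ne0$.

Now no isotropic root $\eta\in\Xi$ is orthogonal to $a$. Indeed, such a root would be orthogonal to $S$. It does not lie in $\Theta$, so it would lie in $\R S+\R\delta$. As $a$ is non-critical, it would lie in $\R S$, contradicting $\phi(\eta)<0$.

We perform the moves of~\S\ref{proc} and carry the pair $(M,a)$ along, as follows.

(1) If $\alpha$ is isotropic, then $(a,\alpha)\ne0$. We keep $(M,a)$, since $N_M^{r_\alpha\Pi}(a)=-N_M^\Pi(a)$ by Lemma~\ref{res}.

(2) If $\alpha$ is non-isotropic and $(a,\alpha)=0$, we keep $(M,a)$, since $r_\alpha a=a$.

(3) If $\alpha$ is non-isotropic and $(a,\alpha)\ne0$, we pass to the pair $(M',r_\alpha a)$ of Proposition~\ref{refl}.

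After each move $M$ is derived, $N_M(a)\ne0$ and $(a,\Gamma)=0$. Moreover, no isotropic root of $\Xi$ is orthogonal to $a$. At the end $\Gamma$ is simple up to signs, which proves the claim for $j+1$.

For $j=r$, Lemmas~\ref{tail} and~\ref{res} give $P_M|_S\ne0$. Since $M$ is derived, $(wP_L)|_S\ne0$ for some $w\in W$. Thus $P_L|_{w^{-1}S}\neq0$, and $\#S=r$.\qed

\section{Integrable modules and vacuum modules}\label{secint}
\subsection{Integrable modules}
For integrable modules the set $\Gamma$ can be chosen simple.

\begin{cor}\label{corint}
Suppose that the form is real on $Q$. Let $L$ be a non-critical irreducible highest weight module which is integrable with respect to all $\alpha\in\Pi_0$ with $(\alpha,\alpha)>0$. Then $\atyp L$ is the largest cardinality of an iso-set $S$, contained in some base, such that $\DS_xL\ne0$ for $x$ as in~\S\ref{DSsetup}.
\end{cor}
\begin{proof}
The upper bound follows from Theorems~\ref{thmDS} and~\ref{thmKW}. Take $\Gamma$ with $\#\Gamma=\atyp L$ and $P_L|_\Gamma\ne0$. On the span of $\delta$ and the even roots of negative square length, the form is semidefinite with kernel $\R\delta$. So this span meets $\R\Gamma$ trivially.

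Therefore in~\S\ref{proc} we can choose $\phi$ positive on the roots of $\Pi_0$ of negative square length. Then all moves of the second kind are reflections in roots of positive square length. These preserve $P_L$ up to a factor $\pm e^\nu$. We arrive at a simple iso-set $S$ with $P_L|_S\ne0$, and Theorem~\ref{thmDS} applies.
\end{proof}

Now let $\fg=\dot\fg^{(1)}$, where the Killing form of the simple Lie superalgebra $\dot\fg$ is non-degenerate. Normalize the form so that $h^\vee>0$. As in~\cite{GK2}, a module is called {\em integrable} if it is integrable with respect to $\dot\fg_{\bar0}$ and to the even roots of positive square length. An integrable irreducible highest weight module $L$ is non-critical, and it is the sum of the finite-dimensional eigenspaces $L_n$ of the derivation $d$.

\begin{cor}\label{corsdim}
For such $L$ one has
$$\sum_n\sdim(L_n)\,q^n\ne0\iff\atyp L=\defect\dot\fg .$$
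\end{cor}
\begin{proof}
Let $S$ be an iso-set of cardinality $\defect\dot\fg$ in a base of $\dot\fg$, and let $x$ be as in~\S\ref{DSsetup}. Then $\sdim L_n=\sdim\DS_xL_n$. If $\atyp L<\defect\dot\fg$, then $\DS_xL=0$ and the series vanishes.

Otherwise take $\Gamma$ with $\#\Gamma=\defect\dot\fg$ and $P_L|_\Gamma\ne0$. By inspection, for each $\gamma\in\Gamma$ there is an even root $\alpha$ of $\dot\fg$ of positive square length which satisfies $(\gamma,\alpha^\vee)=\pm1$ and is orthogonal to $\Gamma\setminus\{\gamma\}$. The translations by these coroots move $\Gamma$ into the root system of $\dot\fg$. The finite Weyl group then moves it, up to signs, into a base of $\dot\fg$. So we can choose $S$ with $\DS_xL\ne0$.

The algebra $\fg_x$ is the affinization of $\dot\fg_x$, which is zero, a semisimple Lie algebra or $\mathfrak{osp}(1|2l)$. Its real roots form the set $\Delta'$ and have positive square length, and $\rho$ restricts to its Weyl vector, see~\cite{DS},\cite{GS},\cite{G1}.

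Let $\ol\mu$ be the highest weight of a summand of $\DS_xL$. This summand is integrable, so $(\mu+\rho,\gamma)>0$ for all positive $\gamma\in\Delta'$. The positive roots in $\pm S+\Z\delta$ do not contribute to $\ell(\mu+\rho)$, and the remaining ones contribute in pairs by (R2). So $\ell(\mu+\rho)$ is even. By Theorem~\ref{thmDS}, the highest weight vectors of all summands have the same parity.

Take the top $n$ with $\DS_xL_n\ne0$. Then $\DS_xL_n$ is a sum of finite-dimensional irreducible $\dot\fg_x$-modules whose highest weight vectors have the same parity. Their superdimensions are non-zero and have the same sign (for $\mathfrak{osp}(1|2l)$ see~\cite{KW1}). Hence $\sdim L_n\ne0$.
\end{proof}

\subsection{Vacuum modules}
Let $\dot\fg$ be a simple basic Lie superalgebra, not of type $A(n,n)$. Denote by $V_k(\dot\fg)$ the simple affine vertex superalgebra of level $k$.

\begin{cor}
Let $k\ne-h^\vee$, and let $x\in\dot\fg_{\bar1}$ satisfy $[x,x]=0$. Then $\DS_xV_k(\dot\fg)$ is a semisimple module over the affinization of $\dot\fg_x$, and its vertex subalgebra generated by $\dot\fg_x$ is $V_k(\dot\fg_x)$. Consequently, $\DS_x$ takes $V_k(\dot\fg)$-modules to $V_k(\dot\fg_x)$-modules.
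\end{cor}
\begin{proof}
By~\cite{DS}, the group of $\dot\fg_{\bar0}$ conjugates $x$ to an element as in~\S\ref{DSsetup}, and this group acts on $V_k(\dot\fg)$. So Theorem~\ref{thmDS} applies. The class of the vacuum vector generates a highest weight submodule of a semisimple module, and such a submodule is irreducible. By~\cite[\S3]{GS}, $\DS_x$ takes modules over a vertex superalgebra $V$ to modules over $\DS_xV$.
\end{proof}

\section{Appendix}
We prove Lemma~\ref{twostep}. Let $a\to b$ and $\nu=a-b$. Let $\phi$ be a real linear function on $Q$ which kills no root, with $\phi(\delta)>0$ and $\phi(\nu)>0$. Let $m_\phi$ be the number of weights $b'$ adjacent to both $a$ and $b$ such that $\phi(a-b')>0$ and $\phi(b'-b)>0$. Define $\ell_\phi$ in the same way as $\ell$, using the roots on which $\phi$ is positive. We show that
$$m_\phi+\ell_\phi(a)+\ell_\phi(b)\equiv1+p(\nu)$$
for every $\phi$. For $\phi=\htt$ this is the lemma.

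\subsection{Independence of $\phi$}
A generic segment joining two functions $\phi$ crosses finitely many walls $\phi(\gamma)=0$, one at a time. Here $\gamma$ is an indivisible real root which is not proportional to $\nu$. Put $z_a=1$ if $(a,\gamma)=0$ and $z_a=0$ otherwise, and define $z_b$ in the same way. Let $d_\gamma$ be the number of roots in $\R_{>0}\gamma$.

At the wall, $\ell_\phi(a)+\ell_\phi(b)$ changes modulo $2$ by $d_\gamma(z_a+z_b)$. The number $m_\phi$ changes modulo $2$ by the number $u$ of common neighbours of $a$ and $b$ on the lines $a+\R\gamma$ and $b+\R\gamma$. We check that $u\equiv d_\gamma(z_a+z_b)$.

Let $\gamma$ be non-isotropic and not integral. Then $u=0$. If $z_a$ or $z_b$ is $1$, then $\gamma$ is odd and $d_\gamma=2$.

Let $\gamma$ be non-isotropic and integral. The weight $r_\gamma a$ is adjacent to $b$ if and only if $r_\gamma b$ is adjacent to $a$. So $u$ is even when $z_a=z_b=0$. If $z_a$ or $z_b$ is $1$, then both adjacencies hold and $\gamma$ is even. In this case $u=2-z_a-z_b$ and $d_\gamma=1$.

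Let $\gamma$ be isotropic, so that $d_\gamma=1$. If $z_a=z_b=0$, then $u=0$. Otherwise the span of $\nu$ and $\gamma$ does not contain $\delta$, because $a$ and $b$ are non-critical. So the sum $\sigma=\sum_{k\ne0}c(\nu+k\gamma)$ is finite, and $u\equiv(z_a+z_b)\sigma$. If $z_a\ne z_b$, then $(\nu,\gamma)\ne0$, and $\sigma+c(\nu)$ is even by (R2). Hence $\sigma$ is odd, as required.

\subsection{A special choice of $\phi$}
Write $\nu=k\beta$ with $\beta$ an indivisible real root and $k>0$. Take $\phi$ to be a small perturbation of a generic function $\phi_0$ with $\phi_0(\beta)=0$ and $\phi_0(\delta)>0$. Then only weights $b'\in a+\R\beta$ contribute to $m_\phi$.

The roots with $\phi_0>0$ contribute an even number to $\ell_\phi(a)+\ell_\phi(b)$. For non-isotropic $\beta$, this holds because the set of these roots is stable under $r_\beta$, and $b=r_\beta a$. For isotropic $\beta$, it follows from (R2) and $(a,\beta)=0$.

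It remains to count the roots proportional to $\beta$. If $\beta$ is non-isotropic, then $m_\phi=0$, and these roots contribute $d_\beta=1+p(\beta)\equiv1+p(\nu)$. If $\beta$ is isotropic, then they contribute $0$, and $m_\phi=k-1\equiv1+p(\nu)$.\qed

\end{document}
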